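\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newenvironment{proof}{\par\noindent{\bf Proof}\quad}{\hspace*{\fill}$\Box$\par\medskip}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\e}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cR}{{\cal R}}

\begin{document}
\title{{\bf On the chromatic number of a random subgraph}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a finite graph $G$, let $G_p$ be the subgraph in which every edge survives independently with probability $p$. Bukh asked whether $\chi(G)=k$ always implies $\E\chi(G_{1/2})=\Omega(k/\log k)$. We show that this fails by a polynomial factor. For every $k\ge2$ and every $p<1$ there is a graph $G$ with $\chi(G)=k$ and $\E\chi(G_p)=O((k\log k)^{2/3})$, where the implied constant is absolute.
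\end{abstract}

\noindent{\bf AMS Classification:} 05C80, 05C15.

\section{Introduction}

By a well known theorem of Bollob\'as \cite{Bo}, a random half of the edges of $K_k$ typically has chromatic number $(1+o(1))k/(2\log_2k)$. Much less is understood when $K_k$ is replaced by another graph of chromatic number $k$. Write $G_p$ for the spanning subgraph of a finite graph $G$ that keeps each edge independently with probability $p$. Bukh \cite{Bu} asked whether there is a constant $c>0$ such that
\begin{equation}\label{bukh}
\E\chi(G_{1/2})\ge \frac{c\,\chi(G)}{\log\chi(G)}
\end{equation}
for every $G$ with at least one edge. This statement is often called Bukh's conjecture. See Bukh, Krivelevich and Narayanan \cite{BKN} for a recent account.

The product of a colouring of $G_{1/2}$ and a colouring of the deleted edges is a colouring of $G$, which gives $\E\chi(G_{1/2})\ge\sqrt{\chi(G)}$. An argument of Alon, Krivelevich and Sudakov \cite{AKS} gives \eqref{bukh} with $\log|V(G)|$ in the denominator. Mohar and Wu \cite{MW} proved the analogue of \eqref{bukh} for the fractional chromatic number. Further classes of graphs were treated by Kupavskii \cite{Ku}, by Shinkar \cite{Sh}, and by Berkowitz, Devlin, Lee, Reichard and Townley \cite{BDLRT}. Estimates for the lower tail of $\chi(G_{1/2})$ appear in \cite{BKN,Sh}.

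In this paper we answer Bukh's question in the negative. The chromatic number can drop by a polynomial factor, even if the probability of deleting an edge is arbitrarily small.

\begin{theorem}\label{th1}
There is an absolute constant $C$ such that for every integer $k\ge2$ and all $p,\xi\in(0,1)$ there is a finite graph $G$ with $\chi(G)=k$ and
$$\Pr\left(\chi(G_p)\le C(k\log k)^{2/3}\right)\ge1-\xi.$$
\end{theorem}

Taking $\xi=1/k$ gives $\E\chi(G_p)\le C(k\log k)^{2/3}+1$.

\section{Proof of Theorem \ref{th1}}

We will design a large family of $q$-colourings together with the graph. Each of them fails on a few edges, but one of them is likely to fail only on deleted edges. The work lies in showing that these colourings cannot be patched together. Section \ref{sint} gives two facts on intersecting families, which relate an arbitrary colouring to the designed ones. Section \ref{sgame} provides the obstruction to patching.

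\subsection{Intersecting families}\label{sint}

Fix integers $2\le s\le\rho\le q$. A family of $\rho$-subsets of $[q]$ is {\em thin} if there is a collection of at most $s^2$ pairs and at most $\rho^s$ sets of size $s$ such that every member of the family contains a set from the collection. Subfamilies of thin families are thin. Our first lemma is a form of the kernel method of Deza, Erd\H{o}s and Frankl \cite{DEF}.

\begin{lemma}\label{lthin}
Let $\cF$ be an intersecting family of $\rho$-subsets of $[q]$. There is $b\in[q]$ such that, for any non-thin $\cF_1,\cF_2\subseteq\cF$ (possibly equal), there are $R_1\in\cF_1$ and $R_2\in\cF_2$ with $R_1\cap R_2=\{b\}$.
\end{lemma}
\begin{proof}
Call $Z\subseteq[q]$ a {\em kernel} of $\cG\subseteq\cF$ if $|Z|<s$ and, for every $A\subseteq[q]$ with $|A|\le\rho$, some $R\in\cG$ has $R\cap A\subseteq Z$. A kernel of $\cG$ is also a kernel of $\cF$.

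If $|Z|<s$ and $Z$ is not a kernel of $\cG$, fix a set $A_Z$ of size at most $\rho$ such that every member of $\cG$ meets $A_Z\setminus Z$. Given $R\in\cG$, start with $Z=\emptyset$ and keep adding to $Z$ an element of $R\cap(A_Z\setminus Z)$. We reach either a kernel or one of at most $\rho^s$ possible sets of size $s$. So $\cG$ is thin whenever there are at most $s^2$ pairs such that each of its kernels contains one of them. In particular, a non-thin family has a kernel.

Let $Z_1,Z_2$ be kernels of $\cG_1,\cG_2$. Choose $R_1\in\cG_1$ with $R_1\cap Z_2\subseteq Z_1$, and then $R_2\in\cG_2$ with $R_2\cap R_1\subseteq Z_2$. This gives
\begin{equation}\label{ker}
\emptyset\ne R_1\cap R_2\subseteq Z_1\cap Z_2 .
\end{equation}
Thus any two kernels of $\cF$ meet.

We may assume that $\cF$ is not thin, and so has a kernel $Z_0$. Suppose that each $b\in Z_0$ is avoided by some kernel $Z_b$. Then every kernel contains a pair $\{b,b'\}$ with $b\in Z_0$ and $b'\in Z_b$, making $\cF$ thin. Hence some $b$ lies in all kernels of $\cF$.

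Now let $\cF_1,\cF_2$ be non-thin and let $Z_2$ be a kernel of $\cF_2$. If every kernel of $\cF_1$ met $Z_2\setminus\{b\}$, then $\cF_1$ would be thin. So $\cF_1$ has a kernel $Z_1$ with $Z_1\cap Z_2=\{b\}$, and we apply \eqref{ker}.
\end{proof}

For a finite set $\Omega$, let $\mu_\sigma$ be the law of a random subset $E$ containing each element independently with probability $\sigma$. Put $K=10^{16}$. A family $\cE\subseteq2^\Omega$ is {\em large} if $\mu_\sigma(\cE)\ge K\sigma^2$. An element $\om\in\Omega$ is a {\em leader} of $\cE$ if $\Pr(\om\in E\mid E\in\cE)\ge2/3$. The next lemma is a stability statement of a familiar kind; compare Dinur and Friedgut \cite{DF}. We prove the form we need by the spectral method of Friedgut \cite{Fr}.

\begin{lemma}\label{llead}
Let $\sigma>0$ be smaller than a suitable absolute constant. Then a large family has at most one leader. If $\cE,\cE'$ are large and every member of $\cE$ meets every member of $\cE'$, then they have a common leader.
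\end{lemma}
\begin{proof}
For distinct $i,j\in\Omega$ we have
\begin{equation}\label{pair}
\Pr(i,j\in E\mid E\in\cE)\le1/K,
\end{equation}
which proves the first assertion. Let $u_i=\Pr(i\in E\mid E\in\cE)$, and define $v_i$ in the same way for $\cE'$.

Independently for each element, put it in $E$ only, in $E'$ only, or in neither, with probabilities $\sigma,\sigma,1-2\sigma$. Expanding the indicators $f,f'$ of $\cE,\cE'$ in the $\sigma$-biased Fourier basis gives
$$0=\E f(E)f'(E')=\sum_{A\subseteq\Omega}\left(\frac{-\sigma}{1-\sigma}\right)^{|A|}\hat f(A)\hat f'(A).$$
Here $\hat f(\emptyset)=\mu_\sigma(\cE)$ and $\hat f(\{i\})=\mu_\sigma(\cE)(u_i-\sigma)/\sqrt{\sigma(1-\sigma)}$. Bounding the terms with $|A|\ge2$ by Cauchy--Schwarz and Parseval, we get
\begin{equation}\label{corr}
\sum_i(u_i-\sigma)(v_i-\sigma)\ge(1-\sigma)^2-\frac{\sigma^2}{\sqrt{\mu_\sigma(\cE)\mu_\sigma(\cE')}}\ge0.99 .
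\end{equation}

Let $D(u\|\sigma)$ denote binary relative entropy. Relative entropy with respect to a product measure is superadditive, so
$$\sum_iD(u_i\|\sigma)\le\ln(1/\mu_\sigma(\cE))\le2\ln(1/\sigma).$$
If $u\le\sqrt\sigma$ then $D(u\|\sigma)\ge(u-\sigma)^2/(2\sqrt\sigma)$. If $u>\sqrt\sigma$ then $D(u\|\sigma)\ge u\ln(u/(e\sigma))\ge\frac u3\ln(1/\sigma)$. With $\tau=10^{-6}$ and $\sigma$ small, it follows that
$$\sum_{u_i\le\sqrt\sigma}(u_i-\sigma)^2\le\tau\qquad\text{and}\qquad\sum_{u_i>\sqrt\sigma}u_i\le6 .$$
Therefore $\sum_i(u_i-\sigma)^2\le7$ and $\sum_{u_i<\tau}(u_i-\sigma)^2\le7\tau$. The same holds for the $v_i$.

Let $I=\{i:u_i,v_i\ge\tau\}$, so that $|I|\le6/\tau$. The indices outside $I$ contribute at most $14\sqrt\tau$ to \eqref{corr}, and so $\sum_Iu_iv_i\ge0.97$. By \eqref{pair} and the Bonferroni inequality, $\sum_Iu_i$ and $\sum_Iv_i$ are at most $1+|I|^2/K\le1.01$. Hence some $\om\in I$ has $u_\om\ge0.96$. The other $u_i$, $i\in I$, sum to at most $0.05$, which forces $v_\om\ge0.92$.
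\end{proof}

\subsection{A covering game}\label{sgame}

A {\em board} is a finite graph $\Gamma$ on a vertex set $V$, together with a collection of {\em moves}. Each move is a pair $(S,T)$ of disjoint subsets of $V$. One may think of $r$ players who each pick a move, and who try to cover all of their sets $T$ by all of their sets $S$.

The edges of $\Gamma$ will be declared {\em open} independently at random. A vertex set is open if all edges inside it are open. We write $N[T]$ for $T$ together with its neighbours. The events in {\bf B2} and {\bf T1} below are increasing, so the bounds given there remain valid if edges are open with larger probabilities.

\begin{lemma}\label{lboard}
For every $r\ge1$ there is $\e_r\in(0,1/2]$ such that, for all $t\ge2$ and $\delta\in(0,1)$, there is a board with the following properties.
\begin{description}
\item[B1] For any moves $(S_1,T_1),\dots,(S_r,T_r)$, not necessarily distinct, one of the sets $T_i\setminus(S_1\cup\dots\cup S_r)$ contains a $t$-clique.
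\item[B2] Let $S\subseteq V$ with $|S|\le\e_r|V|$, and let each edge be open with probability $\delta$. With probability at least $1-\delta^{|V|}$ there is a move $(S,T)$ such that $T$ is open and $|N[T]|\le\delta|V|$.
\end{description}
\end{lemma}

We call this an $(r,t,\delta)$-board. Every move has $T\ne\emptyset$ by {\bf B1}, and so {\bf B2} implies $|V|\ge1/\delta$. It is essential that $\e_r$ does not depend on $t$ or $\delta$.

\medskip\noindent{\bf Remark.} In the proof each player has a message that summarizes his set $S$, and a short list of messages with which his move is correlated. If one player lists another's message, he can act for both. Otherwise the moves are nearly independent, and there is a part of the board that $S_1$ avoids and on which everybody else plays. In both cases one player is eliminated. This dichotomy is modelled on the construction by Haight \cite{Ha} and Ruzsa \cite{Ru} of sets with many differences and few sums, and on its use by Anbalagan et al.\ \cite{AHLNVW}.

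\medskip
\begin{proof}
For $r=1$ put $\e_1=1/2$, and let $\Gamma$ consist of $\lceil1/\delta\rceil$ disjoint cliques of order $u$. The moves are all disjoint pairs $(S,T)$ in which $T$ is a $t$-clique. If $|S|\le|V|/2$, then some component has at least $u/2$ vertices outside $S$. These span $\Omega_t(u^2)$ edge-disjoint $t$-cliques. The probability that none is open is $\exp(-\Omega_{t,\delta}(u^2))$, which is less than $\delta^{|V|}$ for large $u$.

Now let $r\ge2$ and $\e=\e_{r-1}$. Choose $\beta>0$ with
$$\beta\le\frac{\e}{3r},\qquad2\beta^\e\le\frac1{20r},$$
and put $\e_r=\beta/2$. Given $t$ and $\delta$, let $\Gamma_0$ be an $(r-1,t,\delta/(20r))$-board, with vertex set $[\ell]$. Put
$$\gamma=\frac{2^{-\ell}}{10r}\ge(20r)^{-\ell}.$$
Let $U$ be a set of size $n$. The integer $n$ will be fixed last, and no constant chosen before then depends on it.

\medskip\noindent{\bf Rows.}
We claim that there is a constant $\Delta$ such that, for all large $n$, there is a family $\cR$ of injections $[\ell]\to U$, called {\em rows}, with the following properties. We identify a row with its image when convenient.
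\begin{description}
\item[R1] $|\cR|\ge\gamma^{-2}\ln(2/\delta^2)\,n$. Two rows share at most one point, and each point lies in at most $\Delta$ rows.
\item[R2] If $S\subseteq U$ and $|S|\le\beta n$, then at least $2^{-\ell}|\cR|$ rows avoid $S$, and at most $2\gamma|\cR|$ rows have more than $\e\ell$ points in $S$.
\end{description}
To see this, take $Dn$ independent uniformly random maps $[\ell]\to U$, where $D$ is a large integer. For a fixed $S$, one such map avoids $S$ with probability at least $(3/4)^\ell\ge2^{-\ell}+\gamma$. It has more than $\e\ell$ entries in $S$ with probability at most $2^\ell\beta^{\e\ell}\le\gamma$. By Hoeffding's inequality and a union bound, with probability $1-o(1)$ both proportions are within $\gamma/10$ of their means for every $S$.

Delete the maps that are not injective or share two points with another map. Their expected number is $O(1)$. Delete also the maps containing a point that lies in more than $\Delta$ maps. A given map is of this kind with probability at most $D\ell^2/\Delta$. For large $\Delta$, with probability at least $1/2$ we delete at most $\gamma Dn/10$ maps in all. The remaining maps satisfy {\bf R1} and {\bf R2}.

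Place a copy of $\Gamma_0$ on each row. By {\bf R1} these copies are edge-disjoint and induced. Two distinct rows are {\em close} if some row meets both. Rows that are not close are disjoint and have no edge between them. Each row is close to at most $\Lambda=(\ell\Delta)^2$ others. Let $\nu$ be the uniform probability measure on $\cR$, and put
$$\alpha=\frac{\gamma\delta}{2\Lambda},\qquad\zeta=\gamma\alpha^r,\qquad J=\left\lfloor\frac{2r}{\zeta^2}\right\rfloor .$$

\noindent{\bf A code.}
There is a constant $c>0$ such that, for large $n$ and any set $X$ with $|X|\le2^{cn}$, we can choose sets $\cA_x\subseteq\cR$, $x\in X$, as follows. Here $\cA_I=\bigcap_{x\in I}\cA_x$ and $\cA_\emptyset=\cR$.
\begin{description}
\item[A1] $|\nu(\cA_I)-\alpha^{|I|}|\le\zeta^2/6$ for every $I\subseteq X$ with $|I|\le2r$.
\item[A2] For every $x$, the rows of $\cA_x$ that are close to another row of $\cA_x$ have measure at most $\gamma\alpha$.
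\end{description}
Indeed, put each row in each $\cA_x$ independently with probability $\alpha$. The measure in {\bf A2} has mean at most $\Lambda\alpha^2\le\gamma\alpha/2$, and a single row changes it by at most $(\Lambda+1)/|\cR|$. By the bounded differences inequality, each individual requirement in {\bf A1} and {\bf A2} fails with probability $e^{-\Omega(n)}$. A union bound applies when $c$ is small.

For every $\cB\subseteq\cR$ we now fix a set $L(\cB)\subseteq X$ of size at most $J$ such that
\begin{equation}\label{list}
|\nu(\cB\cap\cA_I)-\alpha^{|I|}\nu(\cB)|\le\zeta\qquad\text{for all }I\subseteq X\setminus L(\cB)\text{ with }|I|\le r .
\end{equation}
Its existence follows from the usual second moment argument for list decoding. Let $I_1,\dots,I_N$ be a maximal family of disjoint sets of size at most $r$ that violate the inequality. The functions $h_j=1_{\cA_{I_j}}-\alpha^{|I_j|}$ have norm at most $1$ in $L^2(\nu)$. By {\bf A1} their pairwise inner products are at most $\zeta^2/2$ in absolute value. For a suitable choice of signs,
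$$N^2\zeta^2\le\Big\langle1_\cB,\sum_j\pm h_j\Big\rangle^2\le N+N^2\zeta^2/2 .$$
So $N\le2/\zeta^2$, and we take $L(\cB)=I_1\cup\dots\cup I_N$.

\medskip\noindent{\bf The board.}
Put $u=\lceil2/c\rceil$. Let $\Gamma_1$ be an $(r-1,t,\delta_1)$-board on a set $Y$, where
\begin{equation}\label{d1}
\delta_1\le\delta^{u^2},\qquad2\delta_1\le(\delta^2/2)^u,\qquad(2J+1)\delta_1\le\min\{\e/3,\delta\}.
\end{equation}
Set $n=u|Y|$. Since $|Y|\ge1/\delta_1$, we can take $\delta_1$ so small that $n$ is large enough for the steps above and $J+1\le2^{cn/2}$. A {\em message} is a pair $(Q,i)$ with $Q\subseteq Y$, $|Q|\le\e|Y|/3$ and $i\in\{0,\dots,J\}$. There are at most $2^{cn}$ messages, and we use them as the set $X$.

Replace each vertex of $\Gamma_1$ by an independent {\em block} of $u$ vertices, and each edge by a complete bipartite graph. Let $\Gamma$ be the disjoint union of this graph and the graph on $U$. It has $|V|=2n$ vertices.

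Suppose that $S\subseteq V$ and $|S|\le\e_r|V|=\beta n$. Let $\cM(S)$ be the set of rows avoiding $S$. Let $Q(S)\subseteq Y$ index the blocks with at least $u/r$ vertices in $S$. Then $|Q(S)|\le r\beta|Y|\le\e|Y|/3$. For $T\subseteq V\setminus S$, we declare $(S,T)$ to be a move if there are a message $x=(Q(S),i)$ and a set $\cO\subseteq\cR$ with $\nu(\cO)\le6\gamma\alpha$ such that the following hold.
\begin{description}
\item[M1] For every row $f\in\cA_x\setminus\cO$, the pair $(f^{-1}(S),f^{-1}(T))$ is a move of $\Gamma_0$.
\item[M2] For every message $(Q',i')$ in the list $L=\{x\}\cup L(\cM(S))\cup L(\cO)$, there is a move $(S',T')$ of $\Gamma_1$ such that $S'\supseteq Q(S)\cup Q'$ and all blocks indexed by $T'$ lie in $S\cup T$.
\end{description}

\noindent{\bf Property B1.}
Take $r$ moves $(S_i,T_i)$, with associated $x_i,\cO_i,L_i$.

{\bf Case 1:} $x_i\in L_j$ for some $i\ne j$.\\
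By {\bf M2}, move $j$ supplies a move of $\Gamma_1$ whose first set contains $Q(S_j)\cup Q(S_i)$. Every move $l\ne i,j$ supplies one whose first set contains $Q(S_l)$. Apply {\bf B1} for $\Gamma_1$ to these $r-1$ moves. We obtain $t$ pairwise joined blocks, all inside the same set $S_l\cup T_l$, and none indexed by $Q(S_1)\cup\dots\cup Q(S_r)$. Each of these blocks has fewer than $u/r$ vertices in each of $S_1,\dots,S_r$, so it has a vertex outside their union. These vertices form the required clique.

{\bf Case 2:} $x_i\notin L_j$ for all $i\ne j$.\\
The messages are distinct, since $x_j\in L_j$. Put $I=\{x_2,\dots,x_r\}$. By {\bf R2} and \eqref{list},
$$\nu(\cM(S_1)\cap\cA_I)\ge2^{-\ell}\alpha^{r-1}-\zeta\ge(10r-1)\gamma\alpha^{r-1}.$$
For $i\ge2$, applying \eqref{list} to $\cO_i$ and $I\setminus\{x_i\}$ gives
$$\nu(\cO_i\cap\cA_I)\le\alpha^{r-2}\nu(\cO_i)+\zeta\le7\gamma\alpha^{r-1}.$$
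So some row in $\cA_I$ avoids $S_1$ and lies in none of $\cO_2,\dots,\cO_r$. By {\bf M1}, moves $2,\dots,r$ restrict to moves of $\Gamma_0$ on this row. Now {\bf B1} for $\Gamma_0$ gives the clique.

\medskip\noindent{\bf Property B2.}
Fix $S$ with $|S|\le\beta n$. Let $\cB$ be the set of rows $f$ for which $\Gamma_0$ has no move $(f^{-1}(S),T_f)$ with $f(T_f)$ open. A row with at most $\e\ell$ points in $S$ lies in $\cB$ with probability at most $(20r)^{-\ell}\le\gamma$, independently of the other rows. By {\bf R1}, {\bf R2} and Hoeffding's inequality,
$$\Pr(\nu(\cB)>4\gamma)\le e^{-2\gamma^2|\cR|}\le(\delta^2/2)^n .$$
Call an edge of $\Gamma_1$ open if all $u^2$ corresponding edges of $\Gamma$ are open. By \eqref{d1} and a union bound, the conclusion of {\bf B2} for $\Gamma_1$ holds for all sets of size at most $\e|Y|$ simultaneously, except with probability at most $(2\delta_1)^{|Y|}\le(\delta^2/2)^n$. The two exceptional probabilities sum to at most $\delta^{|V|}$. Assume that neither exception occurs.

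Choose a message $x=(Q(S),i)\notin L(\cB)$, which is possible as there are $J+1$ values of $i$. Let $\cO$ consist of the rows of $\cA_x$ that are in $\cB$ or are close to another row of $\cA_x$. By \eqref{list} and {\bf A2},
$$\nu(\cO)\le4\gamma\alpha+\zeta+\gamma\alpha\le6\gamma\alpha .$$
Let $T\cap U$ be the union of the open sets $f(T_f)$ over $f\in\cA_x\setminus\cO$. No two of these rows are close, so $T\cap U$ is open and {\bf M1} holds. Also $|\cA_x|\le2\alpha|\cR|\le2\alpha\Delta n$, and hence
$$|N[T\cap U]|\le\ell^2\Delta|\cA_x|\le2\alpha\Lambda n\le\delta n .$$

Next go through the at most $2J+1$ messages $(Q',i')$ in $L$. For each, let $S'$ be the union of $Q(S)$, $Q'$ and the sets $N[T']$ from earlier steps. By \eqref{d1}, $|S'|\le\e|Y|$. So we can choose a move $(S',T')$ of $\Gamma_1$ with $T'$ open and $|N[T']|\le\delta_1|Y|$. No edge joins two of the chosen sets $T'$, so their union is open. Let $T\setminus U$ consist of the vertices outside $S$ in the corresponding blocks. Then {\bf M2} holds, $T$ is open, and $|N[T\setminus U]|\le(2J+1)\delta_1n\le\delta n$. Thus $|N[T]|\le\delta|V|$.
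\end{proof}

We use boards only through the following nested version. A similar nesting occurs in the work of Aharoni et al.\ \cite{ABCHJ} on cooperative colourings.

\begin{lemma}\label{ltower}
Let $m\ge0$, $t\ge2$ and $\theta,\xi\in(0,1)$. There are a finite set $P$, edge-disjoint graphs $H_1,\dots,H_m$ on $P$, and a non-empty set $\Phi$ of maps $P\to\{0,1,\dots,m\}$ with the following properties.
\begin{description}
\item[T1] Let each edge be open with probability $\theta$. With probability at least $1-\xi$ there is $\phi\in\Phi$ such that, for every $j\in[m]$, all edges of $H_j$ inside $\phi^{-1}(j)$ are open.
\item[T2] Let $\phi_1,\dots,\phi_m\in\Phi$, and let $\pi$ be a map on $P$ with fewer than $t$ values. Then there is $x\in P$ such that $\phi_i(x)\ne0$ for all $i$, and every $H_j$ has an edge $yy'$ with $\pi(y)=\pi(y')=\pi(x)$.
\end{description}
\end{lemma}
\begin{proof}
For $m=0$ take a single point and the zero map. For $m\ge1$, take $P',H'_j,\Phi'$ for the parameters $m-1,t,\theta,\e_m\xi/2$. Then take an $(m,t,\delta)$-board $\Gamma$ on a set $V$, where $\delta=\min\{\theta^{|P'|^2},\xi/2\}$.

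Put $P=V\times P'$. For $j<m$, let $H_j$ consist of a copy of $H'_j$ on each fibre $\{v\}\times P'$. Let $H_m$ join the fibres of $v$ and $v'$ completely whenever $vv'$ is an edge of $\Gamma$. A map belongs to $\Phi$ if, for some move $(S,T)$, it equals $0$ on the fibres over $S$, equals $m$ on the fibres over $T$, and restricts to a member of $\Phi'$ on each other fibre.

For {\bf T1}, expose the edges inside the fibres. Let $S$ be the set of $v$ whose fibre fails the event in {\bf T1} for $\Phi'$. By Markov's inequality, $|S|\le\e_m|V|$ with probability at least $1-\xi/2$. Now expose $H_m$, and call an edge of $\Gamma$ open if all $|P'|^2$ edges above it are open. By {\bf B2}, with conditional probability at least $1-\xi/2$ there is a move $(S,T)$ with $T$ open. Using a successful member of $\Phi'$ on every fibre outside $S\cup T$ gives the required $\phi$.

For {\bf T2}, let $(S_i,T_i)$ be a move defining $\phi_i$. By {\bf B1}, some $T_l$ contains a $t$-clique that avoids every $S_i$. On the fibre of a vertex $v$ of this clique, each $\phi_i$ is either the constant $m$ or a member of $\Phi'$. Since $\phi_l$ is constant there, at most $m-1$ members of $\Phi'$ occur. By induction the fibre contains a point $x_v$ at which every $\phi_i$ is non-zero, and for which the required edges of $H_1,\dots,H_{m-1}$ exist. Two of the $t$ points $x_v$ have the same value of $\pi$, and they form an edge of $H_m$. Take $x$ to be one of them.
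\end{proof}

\subsection{Proof outline}

Let $m$ be larger than a suitable absolute constant, and put
\begin{equation}\label{par}
\rho=10Km,\quad s=\lceil\log_2\rho\rceil,\quad q=8\rho^2s^2,\quad k=\frac{mq}8,\quad\sigma=\frac2\rho .
\end{equation}
We will construct $G$ with $\chi(G)>k$ and $\Pr(\chi(G_p)\le q)\ge1-\xi$. Here $k=\Theta(m^3\log^2m)$ and $q=\Theta((k\log k)^{2/3})$. Consecutive values of $k$ in \eqref{par} have bounded ratio, so Theorem \ref{th1} follows by passing to a subgraph with the desired chromatic number.

The graph has $m+1$ stages, each built from Lemma \ref{ltower}. A state picks one map $\phi$ at each stage, and determines a $q$-colouring. By {\bf T1}, some state is likely to colour $G_p$ properly. The vertices of a stage include functions of the earlier part of the state, as in long code reductions to graph colouring; see Dinur, Mossel and Regev \cite{DMR}.

Given a proper $k$-colouring of $G$, we work backwards through the stages. At each stage we find $q/8$ colours whose classes essentially agree with a single state on all earlier stages. By {\bf T2}, the stage before it has a position where the colours found so far are of almost no use. This forces another $q/8$ colours, and after $m+1$ rounds we have too many.

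\subsection{The graph and its random subgraph}

We refer to the elements of $[q]$ as {\em values}. Let $\Omega_0$ be a one-point set. For $h=1,\dots,m+1$ in turn, proceed as follows.

A {\em type} of stage $h$ is a triple $w=(R,d,g)$, where
\begin{itemize}
\item $R$ is a $\rho$-subset of $[q]$, called the {\em palette} of $w$;
\item $d=(d_1,\dots,d_m)$ is a sequence of distinct elements of $R$, also regarded as a set;
\item $g$ is a map from $\Omega_{h-1}$ to $R\setminus d$.
\end{itemize}
Let $W_h$ be the set of these types. Apply Lemma \ref{ltower} with our $m$, with
$$t=k^{|W_h|}+1,\qquad\theta=(1-p)^{|W_h|^2},$$
and with failure probability $\xi/(m+1)$. This gives $P_h$, $H_{h,1},\dots,H_{h,m}$ and $\Phi_h$. Put $V_h=P_h\times W_h$ and $\Omega_h=\Omega_{h-1}\times\Phi_h$.

The elements of $\Omega_h$ are called {\em states}. A state $\om=(\om',\phi)\in\Omega_h$ defines a map $c_\om:V_1\cup\dots\cup V_h\to[q]$. It agrees with $c_{\om'}$ on the earlier stages, and on $V_h$ it is given by
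$$c_\om\big(x,(R,d,g)\big)=\begin{cases}g(\om')&\text{if }\phi(x)=0,\\ d_j&\text{if }\phi(x)=j\ge1.\end{cases}$$
The value of a vertex always lies in its palette.

The vertex set of $G$ is the disjoint union of $V_1,\dots,V_{m+1}$. There are two kinds of edges.
\begin{itemize}
\item A {\em hard} edge joins $z$ and $z'$ if $c_\om(z)\ne c_\om(z')$ for every $\om\in\Omega_{m+1}$.
\item A {\em soft} edge joins $(x,(R,d,g))$ and $(x',(R',d',g'))$ in $V_h$ if, for some $j$, we have $xx'\in H_{h,j}$ and $R\cap R'=\{d_j\}=\{d'_j\}$.
\end{itemize}

No hard edge is monochromatic under any $c_\om$. A soft edge as above is monochromatic only if the map $\phi\in\Phi_h$ chosen by $\om$ has $\phi(x)=\phi(x')=j$. Call $xx'\in H_{h,j}$ open if $G_p$ has no edge between $\{x\}\times W_h$ and $\{x'\}\times W_h$. These events are independent, and each has probability at least $\theta$. With probability at least $1-\xi$ the event in {\bf T1} holds at every stage. The resulting state $\om\in\Omega_{m+1}$ gives a proper colouring $c_\om$ of $G_p$. Therefore
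$$\Pr(\chi(G_p)\le q)\ge1-\xi .$$

\subsection{The chromatic number of the graph}

Suppose that $\psi$ is a proper colouring of $G$ with $k$ colours. From now on the word colour refers to $\psi$. Vertices with disjoint palettes are joined by a hard edge. So the palettes of the vertices of any colour $a$ form an intersecting family. Let $b_a\in[q]$ be the value given for this family by Lemma \ref{lthin}.

We call a set of vertices or types thin if its family of palettes is thin. A colour $a$ {\em follows} a state $\om\in\Omega_h$ if the set
$$\{z\in V_1\cup\dots\cup V_h:\ \psi(z)=a,\ c_\om(z)\ne b_a\}$$
is thin. In that case $a$ also follows the projection of $\om$ to each earlier $\Omega_{h'}$.

\begin{lemma}\label{lstep}
Let $1\le h\le m+1$ and $\om^1,\dots,\om^m\in\Omega_h$. Let $F$ be a set of colours, each of which follows some $\om^i$. Then some state in $\Omega_{h-1}$ is followed by at least $q/8$ colours outside $F$.
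\end{lemma}
\begin{proof}
Write $\Omega=\Omega_{h-1}$. A value $b$ is {\em blocked} for $\om\in\Omega$ if $b=b_a$ for some colour $a\notin F$ that follows $\om$. Suppose that the lemma fails. Then fewer than $q/8$ values are blocked for each $\om$.

Let $\phi_i\in\Phi_h$ be the last coordinate of $\om^i$. For $y\in P_h$ put $\pi(y)=(\psi(y,w))_{w\in W_h}$. This map has at most $k^{|W_h|}$ values, so we can fix $x\in P_h$ as in {\bf T2}. By the colour of a type $w\in W_h$ we mean $\psi(x,w)$. We will construct a type that can have no colour.

A type $(R,d,g)$ of colour $a$ is {\em regular} if $b_a\in R\setminus d$. Let $\cE_{a,R}$ be the family of all subsets of $\Omega$ that contain $g^{-1}(b_a)$ for some regular type $(R,d,g)$ of colour $a$. This is an increasing family.

\medskip\noindent{\bf Step 1: exceptional palettes.}
We claim that for each colour $a$ there is a state $\om_a\in\Omega$ such that every palette $R$, outside a union of at most six thin families, has the following properties.
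\begin{description}
\item[P1] Every type of colour $a$ with palette $R$ is regular.
\item[P2] $\mu_\sigma(\{E\in\cE_{a,R}:\om_a\notin E\})<K\sigma^2$.
\item[P3] If a type $(R,d,g)$ of colour $a$ has $g^{-1}(b_a)=\{\om_a\}$, then $b_a$ is blocked for $\om_a$.
\end{description}
Write $b=b_a$.

For {\bf P1} we discard two families. The types of colour $a$ with $b\notin R$ form a thin set, directly by Lemma \ref{lthin}. So do those with $b\in d$. Otherwise Lemma \ref{lthin} gives two such types $w=(R,d,g)$ and $w'=(R',d',g')$ with $R\cap R'=\{b\}$, say $b=d_j=d'_l$. If $j\ne l$, then $(x,w)$ and $(x,w')$ are joined by a hard edge. If $j=l$, take an edge $yy'$ of $H_{h,j}$ with $\pi(y)=\pi(y')=\pi(x)$. Then $(y,w)$ and $(y',w')$ are joined by a soft edge. In either case both ends have colour $a$, a contradiction.

For {\bf P2} we discard three families. Consider regular types $(R,d,g)$ and $(R',d',g')$ of colour $a$ with $R\cap R'=\{b\}$. Their vertices at $x$ are not joined by a hard edge, so some state gives both of them the value $b$. Hence $g^{-1}(b)$ meets $(g')^{-1}(b)$. By Lemma \ref{llead} we obtain:
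\begin{itemize}
\item[$(*)$] If $R\cap R'=\{b\}$, then any large subfamily of $\cE_{a,R}$ and any large subfamily of $\cE_{a,R'}$ have a common leader.
\end{itemize}
For $\om\in\Omega$, let $\cG_\om$ be the set of palettes $R$ such that $\cE_{a,R}$ has a large subfamily with leader $\om$. Let $\cG_*$ be the set of $R$ for which it has a large subfamily with no leader. All of these are palettes of vertices of colour $a$. By $(*)$ and Lemma \ref{lthin}, $\cG_*$ is thin. As leaders are unique, the same argument shows that for disjoint $\Omega',\Omega''\subseteq\Omega$, at least one of $\bigcup_{\om\in\Omega'}\cG_\om$ and $\bigcup_{\om\in\Omega''}\cG_\om$ is thin.

Order $\Omega$ linearly. Let $\om_a$ be the first state for which $\bigcup_{\om\le\om_a}\cG_\om$ is not thin, or the last state if there is none. Then $\bigcup_{\om<\om_a}\cG_\om$ and $\bigcup_{\om>\om_a}\cG_\om$ are both thin. For $R$ outside these two families and $\cG_*$, every large subfamily of $\cE_{a,R}$ has leader $\om_a$. This gives {\bf P2}.

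For {\bf P3} we discard at most one family. Suppose first that $a\in F$, and that $a$ follows $\om^i$. Since $\phi_i(x)\ne0$, every regular type $w=(R,d,g)$ of colour $a$ has $c_{\om^i}(x,w)\in d$, and this value is not $b$. So the regular types of colour $a$ form a thin set, and we discard their palettes. If $a\notin F$ and $a$ follows $\om_a$, then $b$ is blocked for $\om_a$ and there is nothing to prove.

Finally suppose that $a\notin F$ does not follow $\om_a$. Then the vertices $z$ of earlier stages with $\psi(z)=a$ and $c_{\om_a}(z)\ne b$ form a non-thin set. We claim that the types of colour $a$ with $g^{-1}(b)=\{\om_a\}$ form a thin set. Otherwise Lemma \ref{lthin} gives such a type $w$ and such a vertex $z$ whose palettes meet only in $b$. Any state that gives $(x,w)$ the value $b$ extends $\om_a$, and so does not give $z$ the value $b$. Thus $(x,w)$ and $z$ are joined by a hard edge, a contradiction. This completes Step 1.

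\medskip\noindent{\bf Step 2: choosing the palette.}
The thin families of Step 1, over all colours, are witnessed by at most $6ks^2$ pairs and at most $6k\rho^s$ sets of size $s$. Call these sets {\em forbidden}. Form $R_0\subseteq[q]$ by taking each value independently with probability $\lambda=2\rho/q=1/(4\rho s^2)$. By \eqref{par}, and since $4^s\ge\rho^2$, the expected number of forbidden sets in $R_0$ is at most
$$6k\left(s^2\lambda^2+(\rho\lambda)^s\right)\le\frac{3m}8+6ms^{2-2s}\le m .$$
The expected number of colours $a$ with $b_a\in R_0$ is $k\lambda=m\rho/4$. By the Chernoff bound, $|R_0|\ge3\rho/2$ with probability $1-o(1)$ as $m\to\infty$. The same bound shows that, with probability at least $1-ke^{-\rho/12}=1-o(1)$, at most $\rho/2$ values of $R_0$ are blocked for each of the states $\om_a$.

By Markov's inequality we can fix such an $R_0$ that contains at most $\rho/2$ forbidden sets, and contains $b_a$ for at most $m\rho$ colours $a$. Delete one value from each forbidden set in $R_0$, and let $R$ be a $\rho$-subset of what remains. Then:
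\begin{itemize}
\item $R$ satisfies {\bf P1}--{\bf P3} for every colour;
\item the set $A=\{a:b_a\in R\}$ has size at most $m\rho$;
\item for each colour $a$, at least $\rho/2$ values of $R$ are not blocked for $\om_a$.
\end{itemize}

\noindent{\bf Step 3: choosing the type.}
Call $\om\in\Omega$ {\em popular} if $\om=\om_a$ for at least $\rho/4$ colours $a\in A$. There are at most $4m$ popular states. Give them distinct values $g(\om)\in R$, with $g(\om)$ not blocked for $\om$. Choose $m$ other values $d_1,\dots,d_m\in R$. Let $R^*$ be the rest of $R$, so that $|R^*|\ge\rho-5m$.

For each non-popular $\om$, choose $g(\om)$ independently and uniformly from
$$R^*\setminus\{b_a:a\in A,\ \om_a=\om\}.$$
This set has at least $\rho-5m-\rho/4\ge\rho/2$ elements. If $b_a\in R^*$, then $g^{-1}(b_a)$ avoids $\om_a$, and it contains the other states independently with probabilities at most $\sigma$. Since $\cE_{a,R}$ is increasing, {\bf P2} gives
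$$\Pr\left(g^{-1}(b_a)\in\cE_{a,R}\right)\le\frac{K\sigma^2}{1-\sigma}\le\frac{8K}{\rho^2}.$$
As $8K|A|/\rho^2\le4/5$, we can fix $g$ so that $g^{-1}(b_a)\notin\cE_{a,R}$ for every colour $a$ with $b_a\in R^*$.

Let $a$ be the colour of the type $(R,d,g)$. By {\bf P1} this type is regular, so $b_a\in R\setminus d$ and $g^{-1}(b_a)\in\cE_{a,R}$. Hence $b_a\notin R^*$. This means that $g^{-1}(b_a)=\{\om\}$ for a popular state $\om$, for which $b_a$ is not blocked. By {\bf P3}, $\om\ne\om_a$. But $\cE_{a,R}$ contains every set containing $\om$. So the measure in {\bf P2} is at least $\sigma(1-\sigma)\ge K\sigma^2$, a contradiction.
\end{proof}

To finish, apply Lemma \ref{lstep} for $h=m+1,m,\dots,1$. In each round let $F$ be the set of colours found in the previous rounds. Let $\om^1,\dots,\om^m$ be the projections to $\Omega_h$ of the at most $m$ states found in those rounds, padded arbitrarily if there are fewer. Each round yields at least $q/8$ new colours. So $\psi$ has at least $(m+1)q/8>k$ colours. This contradiction shows that $\chi(G)>k$, and Theorem \ref{th1} is proved.

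\section{Concluding remarks}

Let $f_p(k)$ be the infimum of $\E\chi(G_p)$ over all graphs with $\chi(G)=k$. Theorem \ref{th1} and the product colouring bound give
$$k^{1/2}\le f_p(k)=O\left((k\log k)^{2/3}\right)\qquad\text{for all }1/2\le p<1 .$$
We do not know the correct exponent. Our construction cannot go below $2/3$ as it stands. It gains a factor of order $m$, it uses palettes of size $\rho\ge m$, and Step 2 of Lemma \ref{lstep} needs $q$ to be larger than $\rho^2$.

Refining a question of Shinkar \cite{Sh}, Berkowitz et al.\ \cite{BDLRT} conjectured that $f_p(k)\ge c_pk^p$ for some $c_p>0$. This holds when $1/p$ is an integer. Theorem \ref{th1} shows that it fails for every $p\in(2/3,1)$. They also conjectured that for $p\le1/2$ the complete graph minimizes $\E\chi(G_p)$ among graphs of a given chromatic number. Theorem \ref{th1} refutes this for every fixed $p\in(0,1/2]$ and all large $k$.

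Our graphs are extremely large. By the argument of \cite{AKS}, any graph satisfying Theorem \ref{th1} with $p=\xi=1/2$ has at least $\exp(k^{1/3-o(1)})$ vertices. We would like to know how many vertices are really needed for \eqref{bukh} to fail.

\begin{thebibliography}{99}
\bibitem{Bu} B. Bukh, Interesting problems that I am unable to solve, online problem list.
\end{thebibliography}

\end{document}
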